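\documentclass[12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bO}{{\bf 0}}
\newcommand{\one}{{\bf 1}}
\newcommand{\A}{{\cal A}}
\newcommand{\X}{{\cal X}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sig}{\operatorname{signature}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newenvironment{ex}{\medskip\noindent{\bf Example.\ }}{\medskip}
\newenvironment{proof}{\par\noindent\emph{Proof. }}{\hspace*{\fill}$\Box$\par\medskip}

\title{On the homotopy class of real map germs\\ with an isolated zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

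\begin{abstract}
The class in $\pi_{n-1}(S^{p-1})$ of a polynomial germ $(\R^n,\bO)\to(\R^p,\bO)$ with an isolated zero is expressed, for all $n$ and $p$, by signatures of quadratic forms, with a denominator independent of the degree. The functions which occur as the stable class of an algebraic family of such germs are determined completely, in terms of the mod 2 Adams filtration.
\end{abstract}

\bigskip

Let $f:(\R^n,\bO)\to(\R^p,\bO)$, $n\geq p\geq 2$, be a real analytic germ with an isolated zero. On a small sphere the mapping $f/|f|$ defines a class $[f]\in\pi_{n-1}(S^{p-1})$. Its image $\ind f$ in the stable stem $\pi_m^s$, $m=n-p$, will be called the index of $f$. By the {\L}ojasiewicz inequality one may replace $f$ by a Taylor polynomial, so only polynomial germs will be considered.

For $n=p$ this class is the local degree. Eisenbud and Levine \cite{EL} and Khimshiashvili \cite{Kh} proved that the degree of a finite germ is the signature of a quadratic form. Many invariants of real singularities have been computed by reduction to that theorem. For instance, Nowel and Szafraniec \cite{NS} wrote the number of half-branches of a curve as the difference of two local degrees. Parusi\'nski and Szafraniec \cite{PS} showed that in an algebraic family the local degree is a sum of signs of polynomials in the parameters, and that such sums are exactly the algebraically constructible functions of McCrory and Parusi\'nski \cite{MP1}.

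There are similar formulas for intersection numbers of immersions \cite{KNS}, and for the first non-trivial homotopy group of a Stiefel manifold \cite{KN}, \cite{KS}. All these invariants are detected by homology. If $n>p$ then $f/|f|$ is trivial in reduced homology, and we know of no earlier formula for $[f]$.

We prove two theorems. The first one (Theorem \ref{formula}) gives a signature formula for every pair of dimensions:
\[[f]=\sum_i 2^{-c}\sig Q_i(f)\cdot\alpha_i .\]
Here the $\alpha_i$ generate $\pi_{n-1}(S^{p-1})$, the entries of the forms $Q_i(f)$ are polynomials in the coefficients of $f$, and $c$ depends only on $n$ and $p$. The last point is essential, because any semialgebraic function of $d$ parameters with finitely many integer values is $2^{-d}$ times a signature. Unlike the Eisenbud--Levine form, the $Q_i$ are not canonical.

The second and main one (Theorem \ref{main}) describes all possible behaviour of the index. Let $\pi_m^s=F^0\supset F^1\supset\cdots$ be the mod 2 Adams filtration, and let $T$ be a real algebraic set. \emph{A function $T\to\pi_m^s$ is the index of a polynomial family of germs $(\R^{p+m},\bO)\to(\R^p,\bO)$ with isolated zeros, for some $p$, if and only if it is a finite sum of terms}
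\[\alpha\cdot\one_{\{h=0,\ g_1>0,\ldots,\ g_k>0\}},\qquad \alpha\in F^k,\]
\emph{where $h,g_1,\ldots,g_k$ are polynomials.} If $m=0$ then $F^k=2^k\Z$, and one recovers the theorem of Parusi\'nski and Szafraniec. In general one gets the optimal denominator for each stable invariant, and an elementary description of the Adams filtration itself. It also follows that for $m>0$ the only additive invariants given by the sign of a single polynomial are the mod 2 Hopf invariants in stems $1$, $3$ and $7$.

The first theorem uses Anderson's model of a mapping space \cite{An}, in the manner of Chen's iterated integrals. It is close in spirit to Podkorytov's invariants of finite degree \cite{Po}. The second uses Laures' description of Adams towers by manifolds with corners \cite{La}, and approximation methods of Nash, Tognoli, Akbulut and King. A connection of another kind between real algebraic geometry and the mod 2 Adams spectral sequence appears in motivic homotopy theory \cite{BHS}.

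Section 1 recalls facts on sums of signs. Sections 2 and 3 contain the proof of the signature formula. In Section 4 we construct families with a prescribed index. In Section 5 we find the conditions satisfied by the jumps of the index, and in Section 6 we turn such conditions into inequalities. The main theorem, its corollaries and examples are in Section 7.

\section{Preliminaries}

Real algebraic varieties, regular mappings and algebraic vector bundles are understood as in \cite{BCR}. A property holds \emph{generically} on an irreducible set if it holds outside a proper algebraic subset. Chains and homology have coefficients in $\Z/2$, $\chi$ is the Euler characteristic with compact supports, and $\varepsilon^r$ is the trivial bundle of rank $r$.

Let $T$ be a real algebraic set. A subset $\{h=0,\ g_1>0,\ldots,g_k>0\}$, where $h,g_i$ are polynomials, is called \emph{$k$-basic}. Let $\A_c(T)$ denote the group of functions $\theta:T\to\Z$ such that $2^c\theta$ is a finite sum of signs of polynomials. Thus $\A_0(T)$ is the ring of algebraically constructible functions.

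\begin{prop}\label{facts}
\begin{itemize}
\item[(i)] $\A_c\cdot\A_{c'}\subset\A_{c+c'}$, and regular pull-backs preserve $\A_c$. The indicator of a $k$-basic set belongs to $\A_k$.
\item[(ii)] The indicator of any semialgebraic subset of $T$ belongs to $\A_{\dim T}$.
\item[(iii)] Integration with respect to $\chi$ along the fibres of a regular mapping preserves $\A_c$.
\item[(iv)] If $\theta\in\A_c(T\times\R)$ then $\lim_{\eta\to0^+}\theta(\cdot,\eta)\in\A_c(T)$.
\end{itemize}
\end{prop}
\begin{proof} For (i) note that $\one_{\{h=0\}}=1-\sgn h^2$ and $2\cdot\one_{\{g>0\}}=\sgn g+\sgn g^2$. For (ii) and (iii) see \cite{MP1}, \cite{PS}. As for (iv), the limit of $\sgn\sum a_i\eta^i$ is $\sum_i\sgn a_i\cdot\one_{\{a_0=\cdots=a_{i-1}=0\}}$. \end{proof}

Dickmann and Miraglia proved Lam's conjecture: a quadratic form over a formally real field, all of whose signatures are divisible by $2^k$, is an integer combination of $k$-fold Pfister forms modulo torsion in the Witt ring. For the field $\R(T)$ this gives

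\begin{theorem}[\cite{DM}]\label{lam}
If $T$ is irreducible then each $\theta\in\A_k(T)$ is generically an integer combination of indicators of $k$-basic sets.
\end{theorem}

A \emph{normal crossing divisor} $D$ in a nonsingular variety $T$ is a union of nonsingular algebraic hypersurfaces $D_1,\ldots,D_r$ meeting transversally. Put $D_J=\bigcap_{j\in J}D_j$ and $D_\emptyset=T$. The following is Bonnard's wall criterion.

\begin{theorem}[\cite{Bo}]\label{wall}
Let $T$ be compact, nonsingular and irreducible, and let $\theta:T\setminus D\to\Z$ be locally constant, and constant modulo $2$. Suppose that on each irreducible component of each $D_i$ the average of the values of $\theta$ on the two sides agrees generically with a function in $\A_0$. Then $\theta$ agrees generically with a function in $\A_0(T)$.
\end{theorem}

\section{Tame cochains}

Let $Y\subset\R^N$ be a compact semialgebraic set. A semialgebraic $q$-chain in $Y$ is a semialgebraic subset of dimension $\leq q$, taken modulo subsets of dimension $<q$. The sum of chains is their symmetric difference. They form a complex $C_*(Y)$ which computes the homology of $Y$ and is functorial for continuous semialgebraic mappings \cite[Appendix]{MP2}. The image of a chain consists of the points with an odd number of preimages, and its boundary of the points where an odd number of sheets meet.

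Let $\Omega$ be a subset of an algebraic set $T$. A family $\Gamma_t\in C_q(Y)$, $t\in\Omega$, has \emph{order $c$} if there is $\theta\in\A_c(T\times\R^N)$ such that, for each $t\in\Omega$, the set where $\theta(t,\cdot)$ is odd lies in $Y$, has dimension $\leq q$, and represents $\Gamma_t$. A homomorphism $C_q(Y)\to C_{q'}(Y')$ is \emph{tame} if there is $e$ such that it takes every family of order $c$ to a family of order $c+e$, for all $T,\Omega,c$. Sums and compositions of tame homomorphisms are tame.

\begin{lemma}\label{ops}
Intersection with a fixed semialgebraic set, product with $[0,1]$, direct image by a continuous semialgebraic mapping, and the boundary operator are tame.
\end{lemma}
\begin{proof} We use Proposition \ref{facts}. In the first two cases one multiplies $\theta$ by a fixed indicator. In the third case one multiplies it by the indicator of the graph and integrates over the source. For the boundary take
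\[\theta'(t,y)=\lim_{\eta\to0^+}\int_{|z-y|^2=\eta}\theta(t,z)\,d\chi(z).\]
Fix $t\in\Omega$, and triangulate $Y$ compatibly with the set $B$ where $\theta(t,\cdot)$ is odd. Then $\theta'$ is even outside the closure of $B$ and inside its $q$-simplices. Inside a $(q-1)$-simplex it has the parity of the number of adjacent $q$-simplices of $B$. \end{proof}

So the tame homomorphisms $C_q(Y)\to\Z/2=C_0(\mathrm{point})$ form a complex ${\cal T}^*(Y)$, which is functorial in $Y$.

\begin{prop}\label{tame}
The inclusion ${\cal T}^*(Y)\subset\Hom(C_*(Y),\Z/2)$ is a quasi-isomorphism.
\end{prop}
\begin{proof} This holds for a point. It holds for a simplex, since the cone operator is tame by Lemma \ref{ops}. If $Y=Y_1\cup Y_2$ with $Y_1,Y_2$ closed, then the exact sequence
\[0\to C_*(Y_1\cap Y_2)\to C_*(Y_1)\oplus C_*(Y_2)\to C_*(Y)\to0\]
is split in each degree by the tame homomorphisms $\Gamma\mapsto(\Gamma\cap Y_1,\Gamma\setminus Y_1)$ and $(\Gamma_1,\Gamma_2)\mapsto\Gamma_2\cap Y_1$. Hence the corresponding sequence of complexes ${\cal T}^*$ is exact. Now triangulate $Y$, and use the five lemma and induction on the dimension and the number of simplices. \end{proof}

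\section{The signature formula}

Let $X\subset\R^n$ be the boundary of a simplex having the origin in its interior. Order its vertices, and let $X_q$ be the finite set of its $q$-simplices $\sigma:\Delta^q\to X$, the degenerate ones included. For any space $Y$ the face operators of $X$ induce mappings $d^i:Y^{X_{q-1}}\to Y^{X_q}$. A continuous $g:X\to Y$ defines singular simplices
\[g^{(q)}:\Delta^q\to Y^{X_q},\qquad g^{(q)}(z)=\big(g(\sigma(z))\big)_{\sigma\in X_q},\]
and $\partial g^{(q)}=\sum_i d^i\circ g^{(q-1)}$.

Let $S^*$ denote singular cochains. Put $K(S^*)=\bigoplus_qS^*(Y^{X_q})$, where a $j$-cochain in the $q$-th summand has degree $j-q$, and the differential is $\delta+\sum_i(d^i)^*$. For $\gamma=(\gamma_q)$ of degree zero put
\[\langle\gamma,g\rangle=\sum_q\gamma_q(g^{(q)}).\]
This finite sum vanishes if $\gamma$ is a coboundary.

A space is \emph{$2$-finite} if it has finitely many components, and each of them has finitely many non-trivial homotopy groups, all of which are finite $2$-groups. The next lemma is a known case of convergence of Anderson's model \cite{An}.

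\begin{lemma}\label{anderson}
If $Y$ is $2$-finite then every function $[X,Y]\to\Z/2$ has the form $\langle\gamma,\cdot\rangle$ for some cocycle $\gamma\in K(S^*)$.
\end{lemma}
\begin{proof} By the Eilenberg--Moore theorem in Dwyer's form, $S^*$ takes finite homotopy limits of $2$-finite spaces to homotopy colimits of $E_\infty$-algebras (see \cite{Dw}, \cite{Lu}). So $S^*(\operatorname{Map}(X,Y))\simeq X\otimes S^*(Y)$. The right-hand side is the realization of the simplicial algebra $X_q\otimes S^*(Y)\simeq S^*(Y^{X_q})$. Realizations of $E_\infty$-algebras are computed on the underlying complexes, so this is $K(S^*)$. In degree zero the resulting isomorphism with $H^0(\operatorname{Map}(X,Y))$ is $\gamma\mapsto\langle\gamma,\cdot\rangle$. \end{proof}

\begin{prop}\label{torsion}
Let $Y\subset\R^N$ be a compact simply connected semialgebraic set, and let $\lambda:\pi_{n-1}(Y)\to\Z/2^a$ be a homomorphism. For every $c$ there is $c'$ with the following property.

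Suppose that $g_t:X\to Y$, $t\in\Omega\subset T$, are continuous, and that the indicator of the graph of $g_t$ is $\theta(t,\cdot)$, where $\theta\in\A_c(T\times\R^n\times\R^N)$. Then there is $\theta'\in\A_{c'}(T)$ such that $\lambda[g_t]=\theta'(t)\bmod 2^a$ for $t\in\Omega$.
\end{prop}
\begin{proof} The stages $Y_s$ of the Bousfield--Kan tower for the $2$-completion of $Y$ are simply connected, their homotopy groups are finite $2$-groups, and $\pi_{n-1}(Y)\otimes\widehat\Z_2=\varprojlim\pi_{n-1}(Y_s)$ (see \cite{BK}). By compactness, $\lambda$ vanishes on the kernel of $\pi_{n-1}(Y)\to\pi_{n-1}(Y_s)$ for large $s$. Hence $\lambda[g]$ depends only on the class of $g$ in $[X,Y']$, where $Y'$ is a Postnikov section of $Y_s$, and so is $2$-finite.

Write $\lambda[g]=\sum_{j<a}2^jb_j(g)$ with $b_j(g)\in\{0,1\}$. Apply Lemma \ref{anderson} to $Y'$ and pull back to $Y$. We get cocycles $\gamma^j\in K(S^*)$ with $b_j=\langle\gamma^j,\cdot\rangle$.

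Let $S^*_{sa}$ denote cochains on semialgebraic singular simplices. By triangulation and Proposition \ref{tame}, there are natural quasi-isomorphisms
\[S^*\longrightarrow S^*_{sa}\longleftarrow\Hom(C_*,\Z/2)\longleftarrow{\cal T}^*.\]
They induce quasi-isomorphisms of the complexes $K$, because $K$ is the union of its subcomplexes $q\leq q_0$. They respect the pairing with any semialgebraic $g$. So for such $g$ we may assume that $\gamma^j\in K({\cal T}^*)$. These choices do not depend on the family.

The graph of $g_t^{(q)}$ has indicator $\one_{\Delta^q}(z)\prod_\sigma\theta(t,\sigma(z),y_\sigma)$. Thus the chains defined by $g_t^{(q)}$ form a family whose order is bounded in terms of $c$ and $q$. As $\gamma^j$ has finitely many components, all tame, we get $b_j(g_t)\equiv\theta_j(t)\bmod2$, where $\theta_j\in\A_{c''}(T)$ and $c''$ does not depend on the family. Then $\theta_j^{2^a}\equiv b_j\bmod 2^a$, and we may take $\theta'=\sum_j2^j\theta_j^{2^a}$. \end{proof}

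Let ${\cal P}_\ell$ be the space of polynomial mappings $(\R^n,\bO)\to(\R^p,\bO)$ of degree $\leq\ell$. Decompose $\pi_{n-1}(S^{p-1})$ into cyclic groups of infinite or prime power order, with generators $\alpha_i$.

\begin{theorem}\label{formula}
For all $n\geq p\geq2$ there is an integer $c=c(n,p)$ with the following property. For every $\ell$ there are diagonal quadratic forms $Q_i(f)$, whose entries are polynomial functions of $f\in{\cal P}_\ell$, such that if the origin is an isolated zero of $f$ then their signatures are divisible by $2^c$ and
\[[f]=\sum_i2^{-c}\sig Q_i(f)\cdot\alpha_i.\]
\end{theorem}
\begin{proof} Let $\Omega$ be the set of $(f,\eta)\in{\cal P}_\ell\times\R$ such that $\eta>0$ and $f$ has no zeros on $\eta X$. Put $g_{f,\eta}(x)=f(\eta x)/|f(\eta x)|$. By Proposition \ref{facts}(iv) we may pass to the limit $\eta\to0^+$ at the end. We treat the coefficient of each $\alpha_i$ separately.

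If $\alpha_i$ has order $2^a$ then $p\geq3$, and Proposition \ref{torsion} applies to $Y=S^{p-1}$. Indeed, the graph of $g_{f,\eta}$ is given by $x\in X$, $|y|=1$, $y\wedge f(\eta x)=0$, $\langle y,f(\eta x)\rangle>0$, and the number of these inequalities does not depend on $\ell$.

Let $\alpha_i$ have odd order $M$. Its coefficient is locally constant on the semialgebraic set $\Omega$, so it is represented by some $\theta\in\A_e$. Choose $e'\geq e$ with $2^{e'}\equiv1\bmod M$. Then it is also represented by $2^{e'}\theta\in\A_0$.

If $\alpha_i$ has infinite order then, by Serre's theorem, either $n=p$ and the coefficient is $\pm$ the degree, or $n=2p-2$ and it is $\pm H$ or $\pm H/2$, where $H$ is the Hopf invariant. Let $F(x)=f(\eta\,\phi(x))$, where $\phi:\R^{n-1}\to S^{n-1}$ is the inverse stereographic projection. Suppose that $f$ has no zeros on the sphere of radius $\eta$. For generic vectors $a,b\in\R^p$, $e\in\R^{n-1}$, the degree is the signed number of solutions of $F(x)=ua$, $u>0$, and the linking number $H$ is the signed number of solutions of
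\[F(x)=ua,\quad F(x')=u'b,\quad x-x'=u''e,\qquad u,u',u''>0.\]
Up to a universal sign, each solution is counted with the sign of the Jacobian of the system. The Euler integral of this sign over the solution set is a function of $(f,\eta,a,b,e)$ which belongs to $\A_3$. Letting the coordinates of $a,b,e$ tend to $0^+$ one after another selects the generic value, and preserves $\A_3$. \end{proof}

\section{Families with a prescribed index}

Fix $m\geq0$. A function $\varphi:T\to\pi_m^s$ will be called an \emph{index function} if, for some $p$, there is a polynomial mapping $f:T\times\R^{p+m}\to\R^p$ such that for every $t$ the origin is an isolated zero of $f_t$ and $\varphi(t)=\ind f_t$.

If $g:\R^{p+m}\to\R^p$ has a compact set of zeros, let $\ind_\infty g$ be the stable class of $g/|g|$ on a large sphere. It is the framed bordism class of the zeros of a small generic perturbation of $g$. The substitution $g(x)\mapsto|x|^{2e}g(x/|x|^2)$, where $e>\deg_xg$, exchanges polynomial mappings with a compact set of zeros and polynomial germs with an isolated zero, and it exchanges $\ind_\infty$ and $\ind$. So index functions may equally be defined by families of the first kind.

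\begin{lemma}\label{group}
Index functions form a group, which is preserved by polynomial pull-backs and by multiplication by $\one_{\{h\neq0\}}$ and $\one_{\{h=0\}}$. If $g_t^{-1}(\bO)$ is compact whenever $h(t)\neq0$, then the function equal to $\ind_\infty g_t$ for $h(t)\neq0$, and to zero elsewhere, is an index function.
\end{lemma}
\begin{proof} Replacing $g(x)$ by $(g(x),y)$ one may increase $p$. The mapping
\[\big((1-y)g(x)+yg'(x),\ y^2-y\big)\]
has index $\ind_\infty g'-\ind_\infty g$. For the last assertion use $(g_t(x),\,h(t)^2y-1)$. The rest follows. \end{proof}

By a \emph{$k$-corner} we mean a compact $(m+k)$-manifold $N$ with corners, whose boundary is the union of transversal faces $\partial_1N,\ldots,\partial_kN$, together with a stable splitting $\xi_1\oplus\cdots\oplus\xi_k$ of its normal bundle and a trivialization of each $\xi_j$ over $\partial_jN$. The closed $m$-manifold $\bigcap_j\partial_jN$ is then framed. Denote its class by $\partial N\in\pi_m^s$. The \emph{characteristic numbers} of $N$ are the numbers $\langle\omega_1\cdots\omega_k,[N]\rangle$, where $\omega_j$ is a monomial of positive degree in the relative Stiefel--Whitney classes $w_i(\xi_j)\in H^i(N,\partial_jN)$.

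Recall that $2F^k\subset F^{k+1}$, and that every $F^k$ contains the odd torsion.

\begin{prop}[cf. \cite{La}]\label{corner}
The subgroup $F^k$ consists of the classes $\partial N$ of $k$-corners. The characteristic numbers of $N$ determine $\partial N$ modulo $F^{k+1}$.
\end{prop}
\begin{proof} Let $E$ be the cofibre of the unit $S^0\to MO$. The Pontryagin--Thom construction for manifolds with corners \cite{La} associates to $N$ an element of $\pi_{m+k}(E^{\wedge k})$, and every element arises in this way. The mapping $E^{\wedge k}\to S^k$ takes it to $\partial N$, up to a universal sign. By Thom's theorem $MO$ is a wedge of suspensions of $H\Z/2$, so the spectra $\Sigma^{-k}E^{\wedge k}$ form an Adams tower. This gives the first assertion.

The characteristic numbers determine the Hurewicz image in $H_{m+k}(E^{\wedge k})$. An element with zero Hurewicz image vanishes in $\pi_{m+k}(MO\wedge E^{\wedge k})$, and so lifts to the next stage of the tower. \end{proof}

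\begin{prop}\label{switch}
If $\alpha\in F^k$ then $\alpha\cdot\one_{\{t_1>0,\ldots,t_k>0\}}$ is an index function on $\R^k$.
\end{prop}
\begin{proof} Take a $k$-corner $N$ with $\partial N=\alpha$. Doubling it successively along the faces we get a closed manifold $W$, smooth functions $h_j$ with $N=\{h_1\geq0,\ldots,h_k\geq0\}$, and a folding retraction $W\to N$ which maps $\{h_j=0\}$ to $\partial_jN$. Extend $\xi_j$ to $W$ by pull-back on $\{h_j\geq0\}$, and trivially on $\{h_j\leq0\}$. Extend its trivialization over $\{h_j\leq0\}$ to a bundle homomorphism $A_j:\varepsilon^{r_j}\to\xi_j$.

By the Benedetti--Tognoli theorem \cite{BT}, we may assume that $W\subset\R^M$ is a nonsingular algebraic set on which every vector bundle is isomorphic to an algebraic one. Let $\nu$ be its normal bundle. After stabilization there is a homomorphism $\Phi:\bigoplus\xi_j\to\nu$ on $W$ which restricts to the given isomorphism on $N$. Approximating, we may assume that $\Phi$ and the $A_j$ are regular. On the Zariski open set $U$ where all of them are invertible, they define a regular framing of $\nu$.

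Put $\rho_j=\det(A_j^*A_j)\geq0$, and choose $\delta>0$ such that $\rho_j>\delta$ on $\{h_j\leq0\}$ for all $j$. Then $\rho=(\rho_1,\ldots,\rho_k)$ has fibres over $(0,\delta]^k$ which are compact and lie in $U\cap\operatorname{int}N$. The framed class of a regular fibre $\rho^{-1}(\tau)$ does not depend on $\tau\in(0,\delta]^k$. For generic $\tau$ put
\[M_j=N\cap\{h_i=0\ (i\leq j),\ \ \rho_i=\tau_i\ (i>j)\}.\]
Then
\[N\cap\{h_i=0\ (i<j),\ \ \rho_j\geq\tau_j,\ \ \rho_i=\tau_i\ (i>j)\}\]
lies in $U$, and is a framed bordism between $M_{j-1}$ and $\pm M_j$. Hence $\rho^{-1}(\tau)=M_0$ has class $\pm[M_k]=\pm\alpha$.

It remains to write equations. The conormal frame on $U$ is a combination, with regular coefficients, of the differentials of generators of the ideal of $W$. Multiplying by the square of a common denominator, we get polynomials $G=(G_1,\ldots,G_q)$, $q=M-m-k$, which vanish on $W$ and whose differentials on $U$ are a positive multiple of that frame. They generate the ideal of $W$ in the local ring of each point of $U$. So $G^{-1}(\bO)\setminus U$ is the zero set of a polynomial $v\geq0$. Extend $\rho$ to a regular mapping on $\R^M$, and put
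\[g_t(x,y)=\Big(G(x),\ \ yv(x)-1,\ \ \Big(\rho_j(x)-\frac{\delta t_j}{1+t_j^2}\Big)_{j\leq k}\Big).\]
The positive denominators may be cleared. The first two groups of equations define, transversally, a copy of the framed manifold $U$. If some $t_j<0$ then $g_t$ has no zeros. If all $t_j>0$ then its zero set is compact and its index is $\pm\alpha$, with a sign independent of $t$. Apply Lemma \ref{group} with $h=t_1\cdots t_k$. \end{proof}

\section{Jumps of the index}

Let $D$ be a normal crossing divisor, and let $\varphi$ be locally constant outside $D$. Near a point $s\in D_J$ which lies on no other $D_i$, the complement of $D$ consists of $2^{|J|}$ orthants. Denote by $\varphi_J(s)$ the alternating sum of the values of $\varphi$ on them. It is defined up to sign.

\begin{prop}\label{jump}
Let $\varphi$ be an index function on an irreducible set $T$. There exist a compact nonsingular irreducible variety $\overline T$ and a normal crossing divisor $D$ such that $\overline T\setminus D$ is isomorphic to a Zariski open subset of $T$ on which $\varphi$ is locally constant, and the following holds.

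If $|J|=k$ and $S$ is an irreducible component of $D_J$, then generically on $S$ the function $\varphi_J$ takes values in $F^k$ and is constant modulo $F^{k+1}$.
\end{prop}
\begin{proof} Put $d=\dim T$. Let $\varphi(t)=\ind_\infty g_t$, where $g_t:\R^n\to\R^p$.

\medskip\noindent\emph{(a) A family of framed manifolds.}
The function $r\mapsto\min_{|x|=r}|g_t(x)|$ is positive for large $r$, and satisfies a polynomial equation of degree bounded independently of $t$. So after multiplication by a fixed power of $1+|x|^2$ all $g_t$ are proper. Let $a$ be a regular value of $g$ on $T_{\rm reg}\times\R^n$. By the theorems of Sard and Hardt, there is a non-empty Zariski open $U\subset T_{\rm reg}$ such that $Z=\{(t,x)\in U\times\R^n\mid g_t(x)=a\}$ is proper and submersive over $U$. The fibres $Z_t$ are framed manifolds of class $\varphi(t)$, so $\varphi$ is locally constant on $U$.

By resolution of singularities we may assume that $U=\overline T\setminus D$, where $\overline T$ is the real locus of a smooth projective scheme $\overline{\bf T}$. Take a smooth affine scheme $\bf Z$ over $\R$ with real locus $Z$, on which $dg$ is surjective, and let $\pi:{\bf Z}\to\overline{\bf T}$ be the projection. As $\bf Z$ is affine, $dg$ splits and gives an algebraic isomorphism
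\begin{equation}\label{frame}
\pi^*T\overline{\bf T}\oplus\varepsilon^n\simeq T{\bf Z}\oplus\varepsilon^p.
\end{equation}
Take a smooth projective compactification of $\bf Z$ to which $\pi$ extends, and whose boundary is a union of smooth irreducible divisors. Let $\overline Z$ be its real locus. Since $Z$ is dense in $\overline Z$ and proper over $U$, the real points of the boundary lie over $D$. A boundary divisor with a real point has a Zariski dense set of real points. Hence it is mapped into the Zariski closure of $D$.

Choose a Zariski open $T'\subset\overline T$ meeting $S$, and regular functions $u=(u_1,\ldots,u_k)$, $v=(v_1,\ldots,v_{d-k})$ on $T'$ with everywhere independent differentials, such that
\[D\cap T'=\{u_1\cdots u_k=0\},\qquad S\cap T'=\{u=\bO\}.\]
Put $W=\pi^{-1}(T')\subset\overline Z$, and $W_j=W\cap\{u_j\neq0\}$. Together with $(du,dv)$, the isomorphism (\ref{frame}) stably frames $\bigcap_jW_j$. This framing and $(du,dv)$ induce the original framing on each $Z_t$.

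\medskip\noindent\emph{(b) Splitting the normal bundle.}
Let $R$ be the ring of regular functions on $W$. It is noetherian and regular of finite dimension, and its maximal ideals are the points of $W$. Let $E$ be the projective module of sections of $TW\oplus\varepsilon^p$. The function $u_1\cdots u_k$ vanishes on every boundary divisor which meets $W$. So the framing is an isomorphism of $R^{d+n}$ with $E$ over $R[1/u_1\cdots u_k]$. Multiplying it by an even power of $u_1\cdots u_k$, we get an injection $\iota:R^{d+n}\to E$. Put
\[E_j=\{e\in E\mid(u_1\cdots u_j)^le\in\operatorname{im}\iota\ \mbox{ for some }l\}.\]
Then $E_0=\operatorname{im}\iota$, $E_k=E$, and $E_j/E_{j-1}$ is annihilated by a power of $u_j$.

Choose finite projective resolutions of the $E_j$, of length zero for $E_0$ and $E_k$, and lift the inclusions $E_{j-1}\subset E_j$. The cone of the $j$-th lift is a bounded complex of algebraic vector bundles which is exact on $W_j$, so it defines a class in $KO(W,W_j)$. The composition of the lifts is $\iota$. Hence the sum of these classes is the class of $\iota$ in $KO(W,\bigcap W_j)$.

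Using algebraic metrics, fold each complex into a single regular homomorphism $\partial+\partial^*$ between its even and odd parts, and add a complementary bundle to make the source trivial. In this way the negative of the $j$-th class is represented by a regular homomorphism $A_j:\varepsilon^r\to\xi_j$ which is invertible on $W_j$. We may take $r\geq m+k$. So the normal bundle of $W$ is stably isomorphic to $\bigoplus\xi_j$, and on $\bigcap W_j$ its trivialization by the $A_j$ is homotopic to the framing from (a).

For generic $s\in S$, $v(s)$ is a regular value of $v\circ\pi$. In the coordinates $(u,v)$ near $s$ take a small box $\{|u_j|\leq\delta_j,\ v=v(s)\}$, with generic $\delta_j$. Its preimage $N_s\subset W$ is a $k$-corner, with faces $|u_j|=\delta_j$. The intersection of the faces consists of the fibres over the $2^k$ vertices, and at adjacent vertices one normal direction is reversed. Thus
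\[\varphi_J(s)=\pm\partial N_s\in F^k.\]

\medskip\noindent\emph{(c) Characteristic numbers.}
By Proposition \ref{corner}, it remains to show that each characteristic number of $N_s$ is generically constant on $S$.

Let $L\subset\varepsilon^{r-i+1}\subset\varepsilon^r$ be the tautological line bundle on $\R P^{r-i}$. The relative class $w_i(\xi_j)$ is the direct image of the relative Euler class of the section $A_j|L$ of $\Hom(L,\xi_j)$ on $W\times\R P^{r-i}$. Take one such projective space for each factor of $\omega_1\cdots\omega_k$, and let $\Pi$ be their product. The direct sum of the sections is a regular section $\sigma$ of a bundle of rank $m+k+\dim\Pi$ on $W\times\Pi$. Each $j$ occurs at least once, so the zeros of $\sigma$ lie over $S$. The characteristic number is the parity of the number of zeros in $N_s\times\Pi$ of a small transversal perturbation of $\sigma$.

Take a smooth affine scheme with real locus $W\times\Pi$, on which $\sigma$, $\pi$ and $v\circ\pi$ are defined. For a general real section $b$, the equation $\sigma(y)=\eta b(y)$, $\eta\neq0$, defines transversally a variety $\Gamma$ of dimension $d-k+1$. Let $\Gamma'$ be the closure in $\overline{\bf T}\times\mathbb{A}^1$ of the cycle $(\pi\times\mathrm{id})_*\Gamma$. Let $\mu$ be the multiplicity of $S\times\{0\}$ in the intersection of $\Gamma'$ with $\{\eta=0\}$.

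For generic $s\in S$, the mapping $(v,\eta)$ has local degree $\mu$ on $\Gamma'$ at $(s,0)$. By generic smoothness, it is a finite unramified covering on $\Gamma$ over $(v(s),\eta)$ for small $\eta\neq0$. Hence, in the slice $v=v(s)$, exactly $\mu$ complex zeros $y$ of $\sigma-\eta b$ satisfy $\pi(y)\to s$ as $\eta\to0^+$, and they are non-degenerate. The real ones among them are precisely the zeros in $N_s\times\Pi$. The others come in conjugate pairs. So the characteristic number equals $\mu\bmod2$, which does not depend on $s$. \end{proof}

\section{Functions with values in $\Z/2$}

The next proposition is a geometric form of a question of Coste and Marshall \cite[Question 2]{Ma}. Its analogue for Nash constructible functions was proved in \cite{MP2}. We need it only as a tool, and include a proof. The combination of bordism and approximation is in the spirit of Ischebeck and Sch\"ulting \cite{IS}.

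\begin{prop}\label{mod2}
Let $D$ be a normal crossing divisor in a compact nonsingular irreducible variety $T$, and let $\psi:T\setminus D\to\Z/2$ be locally constant. Suppose that, whenever $|J|=k$, the function $\psi_J$ is generically constant on each irreducible component of $D_J$.

Then there is $\theta\in\A_k(T)$ such that generically $\psi=\theta\bmod2$.
\end{prop}
\begin{proof} We may assume that $k\geq1$. Put $d=\dim T$. Regard each $\psi_I$ as a chain of top dimension in $D_I$. Then $\partial\psi_I=\sum_{i\notin I}\psi_{I\cup\{i\}}$. If $|J|=k$ then $\psi_J$ is the fundamental cycle of a union $C_J$ of irreducible components of $D_J$, and $\psi_{J\cup\{i\}}=0$. Below, $J$ always has $k$ elements.

\medskip\noindent\emph{(a) A relative cycle.}
Let $s_i$ be a regular section of an algebraic line bundle $L_i$ which defines $D_i$ transversally, $1\leq i\leq r$. Put
\[\X=\{(x,g,e)\mid x\in T,\ \ g\in\R^r,\ \ e_i\in(L_i)_x,\ \ s_i(x)=g_ie_i\}.\]
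This variety is nonsingular, and $g:\X\to\R^r$ is a submersion. Let $M\subset\X$ be the manifold with corners where all $g_i\geq0$ and at most $k$ of them vanish. Its deepest strata are the disjoint sets $M_J=M\cap\{g_j=0,\ j\in J\}$. The projection to $T$ maps $\partial M$ into $D$.

For $|I|\leq k$ let $z_I$ be the $d$-chain in $M$ given by
\[x\in\psi_I,\qquad 0\leq g_i\leq1,\ e_i=0\ \ (i\in I),\qquad g_i=1,\ e_i=s_i(x)\ \ (i\notin I).\]
The part of $\partial z_I$ lying over $\psi_{I\cup\{i\}}$ cancels the face $g_i=1$ of $z_{I\cup\{i\}}$. So $z=\sum z_I$ defines a class in $H_d(M,\partial M)$. Its image in $H_d(T,D)$ is $\psi$. Its iterated boundary in $H_{d-k}(M_J)$ is the class of a regularly embedded copy of $C_J$.

\medskip\noindent\emph{(b) A manifold with algebraic corners.}
Choose a section $\kappa:H\Z/2\to MO$ of the Thom class. Then $\kappa_*z\in MO_d(M,\partial M)$ has fundamental class $z$, and its iterated boundaries are the images of $\kappa_*[C_J]\in MO_{d-k}(C_J)$.

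Each $\kappa_*[C_J]$ is represented by a regular mapping from a compact nonsingular variety. Indeed, $[C_J]$ is Atiyah dual to the Thom class of the normal bundle of $C_J$ in an affine space. That class is induced by the regular Gauss mapping $\gamma:C_J\to G$ to a Grassmannian. So $\kappa_*[C_J]$ is Poincar\'e dual to $\gamma^*y$ for some $y\in MO^0(G)$. Every bordism class of $G$ is represented by a regular mapping from a compact nonsingular variety \cite[\S2.7]{AK}. After a general rotation a representative of $y$ is transverse to $\gamma$, and the fibre product is the required variety.

By the Pontryagin--Thom construction, $\kappa_*z$ is represented by a compact submanifold $P\subset M\times\R^N$ which is transverse to all faces. By homotopy extension we may prescribe its deepest corners within their bordism classes. So we may assume that $C=P\cap\bigcup_J(M_J\times\R^N)$ is a nonsingular algebraic subset of $\X\times\R^N$.

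\medskip\noindent\emph{(c) Approximation.}
Identify points of a large Grassmannian $G'$ with orthogonal projections. On a neighbourhood of $P$ in $\X\times\R^N$ there are a smooth mapping $\beta$ to $G'$ and a smooth section $w$ of the induced tautological bundle, transverse to zero on all faces, such that $P=\{w=0,\ g\geq0\}$. Over $C$ this bundle is the normal bundle of $C$ in the varieties $\{g_j=0,\ j\in J\}$, which is algebraic. So we may take $\beta$ regular on $C$.

By the relative Weierstrass theorem \cite[\S2.8]{AK}, we can approximate $\beta$ and $w$ near $P$ by a regular symmetric matrix function $\beta'$ and a regular vector function $w'$, which agree with them on $C$. Put
\[V=\{(y,\Pi)\in\X\times\R^N\times G'\mid(1-\Pi)\beta'(y)\Pi=0,\ \ \Pi w'(y)=0\}.\]
These equations form a section of an algebraic bundle. For $\beta'=\beta$, $w'=w$ they reduce near the graph of $\beta$, transversally, to $\Pi=\beta(y)$, $w(y)=0$. Hence, for a close approximation, $V\cap\{g\geq0\}$ has an open compact subset $P'$ which is a small face-preserving deformation of the graph of $\beta|P$, and $V$ is nonsingular of dimension $d$ along $P'$. The deepest corner of $P'$ is a small deformation of the graph $C'$ of $\beta|C$ and contains it. So it equals $C'$, which is algebraic.

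\medskip\noindent\emph{(d) The wall criterion.}
Replace $V$ by the Zariski closure of $P'$. Compactify and resolve it without changing a neighbourhood of $P'$, so that $\{g_1\cdots g_r=0\}$ agrees near $P'$ with a normal crossing divisor. The function $2^k\one_{P'}$ is locally constant outside this divisor. On an intersection of $j$ of its hypersurfaces, the iterated average of $2^k\one_{P'}$ is generically $2^{k-j}\one_{P'}$. It vanishes if $j>k$. If $j=k$ it is the indicator of the algebraic set $C'$, and so is generically constant on each irreducible component. If $j<k$ it is even. By Theorem \ref{wall} and descending induction on $j$, the function $2^k\one_{P'}$ agrees with a function in $\A_0(V)$ outside a set of dimension $<d$.

By Proposition \ref{facts}(iii), the number of points in a fibre of $P'\to T$ agrees generically with some $\theta\in\A_k(T)$. Its parity is $\psi$, because the fundamental class of $P'$ is mapped to $\psi\in H_d(T,D)$. \end{proof}

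\section{The index in algebraic families}

\begin{theorem}\label{main}
Let $T$ be a real algebraic set, let $m\geq0$, and let $\varphi:T\to\pi_m^s$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] for some $p$ there is a polynomial family $f_t:(\R^{p+m},\bO)\to(\R^p,\bO)$, $t\in T$, of germs with an isolated zero such that $\varphi(t)=\ind f_t$,
\item[(ii)] $\varphi=\sum_i\alpha_i\one_{B_i}$, where the sum is finite, $B_i$ is $k_i$-basic, and $\alpha_i\in F^{k_i}$.
\end{itemize}
\end{theorem}
\begin{proof} (ii)$\Rightarrow$(i) follows from Proposition \ref{switch} and Lemma \ref{group}.

(i)$\Rightarrow$(ii) Let ${\cal S}(T)$ be the group of functions as in (ii). It is preserved by multiplication by $\one_{\{h=0\}}$, and by extension by zero from algebraic subsets. By noetherian induction it is enough to show that, if $T$ is irreducible, then $\varphi$ agrees generically with an element of ${\cal S}(T)$.

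We construct $\sigma_k\in{\cal S}(T)$ such that $\varphi-\sigma_k$ generically takes values in $F^k$. Put $\sigma_0=0$, and suppose that $\sigma_k$ is given. By the first part of the proof, $\varphi-\sigma_k$ is an index function, so Proposition \ref{jump} applies to it. Choose $\alpha_i\in F^k$ which form a basis of the $\Z/2$-vector space $F^k/F^{k+1}$, and write
\[\varphi-\sigma_k\equiv\sum_i\psi^i\alpha_i\bmod F^{k+1}\quad\mbox{on }\overline T\setminus D.\]
Signs play no role in $F^k/F^{k+1}$. So each $\psi^i$ satisfies the assumption of Proposition \ref{mod2}. By that proposition and Theorem \ref{lam}, generically $\psi^i\equiv\theta_i\bmod2$, where $\theta_i$ is an integer combination of indicators of $k$-basic subsets of $T$. Put $\sigma_{k+1}=\sigma_k+\sum\theta_i\alpha_i$.

For $d=\dim T$, the function $\varphi-\sigma_d$ is generically a combination of indicators of semialgebraic sets with coefficients in $F^d$. By Proposition \ref{facts}(ii) and Theorem \ref{lam}, it agrees generically with an element of ${\cal S}(T)$. \end{proof}

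For a semialgebraic function $\theta$ on $\R^k$ with finitely many values put
\[\Delta\theta=\sum_{\epsilon\in\{\pm1\}^k}\epsilon_1\cdots\epsilon_k\lim_{\eta_1\to0^+}\cdots\lim_{\eta_k\to0^+}\theta(\epsilon_1\eta_1,\ldots,\epsilon_k\eta_k).\]
If $\theta$ is the sign of a non-zero polynomial then the limit is $\pm$ a monomial in $\epsilon$, so $\Delta\theta\in\{0,\pm2^k\}$. Hence
\begin{equation}\label{delta}
\Delta\theta\in2^{k-c}\Z\quad\mbox{for }\theta\in\A_c(\R^k),\ c\leq k.
\end{equation}

\begin{cor}\label{orthant}
A class $\alpha\in\pi_m^s$ has Adams filtration at least $k$ if and only if there is a polynomial family $f_t$, $t\in\R^k$, of germs with an isolated zero, whose index equals $\alpha$ if all $t_j>0$ and equals zero otherwise.
\end{cor}
\begin{proof} Such a family exists for $\alpha\in F^k$ by Proposition \ref{switch}. Conversely, if it exists then $\alpha=\sum_i\Delta(\one_{B_i})\alpha_i$, with $\alpha_i,B_i$ as in Theorem \ref{main}. By (\ref{delta}) and $2F^j\subset F^{j+1}$, each term belongs to $F^k$. \end{proof}

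\begin{cor}\label{denominator}
Let $\lambda:\pi_m^s\to\Z/2^a$ be a homomorphism, and let $c\geq0$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] for every polynomial family of germs with an isolated zero there are polynomials $g_i$ such that $\lambda(\ind f_t)=2^{-c}\sum_i\sgn g_i(t)\bmod2^a$,
\item[(ii)] $\lambda(F^k)\subset2^{k-c}(\Z/2^a)$ for all $k\geq c$.
\end{itemize}
\end{cor}
\begin{proof} If $B$ is $k$-basic then $2^{\max(k-c,0)}\one_B\in\A_c$, so (ii) implies (i) by Theorem \ref{main}. For the converse apply (\ref{delta}) to the families of Corollary \ref{orthant}. \end{proof}

If $m>0$ and $k>(m+3)/2$ then $F^k$ has odd order, by Adams' vanishing theorem \cite{Ad2}. So the $2$-primary part of the index is always a combination of indicators of sets given by at most $(m+3)/2$ inequalities. This bound does not depend on the degree, on the number of variables, or on the number of parameters. On the other hand, every semialgebraic function with values in the odd torsion is an index function.

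\begin{cor}\label{hopf}
Let $m>0$, and let $\lambda:\pi_m^s\to\Z/2$ be a non-zero homomorphism. Then $(-1)^{\lambda(\ind f_t)}$ is generically the sign of a polynomial, for every family over an irreducible set, if and only if $m\in\{1,3,7\}$ and $\lambda$ is the mod $2$ Hopf invariant.
\end{cor}
\begin{proof} If $\lambda(F^2)=0$ then, by Theorem \ref{main}, this function is generically a product of signs of polynomials. If $\lambda(F^2)\neq0$ then for some family over $\R^2$ it equals $1-2\cdot\one_{\{t_1>0,\,t_2>0\}}$. There $\Delta$ takes the value $-2$, so the function is not generically the sign of a polynomial. By Adams' theorem \cite{Ad1}, $\pi_m^s/F^2$ is non-zero only for $m=1,3,7$, where it is $\Z/2$ and is detected by the Hopf invariant. \end{proof}

\begin{ex} Let $m=1$, so that $\pi_1^s=\Z/2$ is generated by the Hopf class $\eta$. The germs
\[f_t(z,w)=(z\bar w,\ |z|^2-t|w|^2+|w|^4):(\C^2,\bO)\to(\C\times\R,\bO)\]
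have an isolated zero for all $t\in\R$. If $t>0$ then the quadratic part is a rescaled Hopf mapping, and $\ind f_t=\eta$. If $t\leq0$ then the last component is non-negative, and $\ind f_t=0$. By Corollary \ref{orthant}, no family in any number of variables has index $\eta$ on a quadrant of the plane and zero elsewhere.
\end{ex}

\begin{ex} Let $m=3$, so that $\pi_3^s=\Z/24$ with generator $\nu$. The subgroups $F^1,F^2,F^3$ are generated by $\nu,2\nu,4\nu$, and $F^k$ is generated by $8\nu$ for $k\geq4$. By Theorem \ref{main}, a semialgebraic function $\varphi:T\to\Z/24$ is an index function if and only if there are polynomials $g_i$ with
\[2\varphi\equiv\sum_i\sgn g_i\bmod16.\]
The product $f_{t_1}\times f_{t_2}\times f_{t_3}:(\R^{12},\bO)\to(\R^9,\bO)$ of germs from the previous example has index $\eta^3=12\nu$ on an octant and zero elsewhere. This is impossible for $\nu$ and for $2\nu$.
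\end{ex}

\begin{ex} Let $\lambda$ be the Kervaire invariant, in a stem where it is non-zero, for instance $m=2,6,14,30$. By Browder's theorem \cite{Br}, $\lambda(F^3)=0$ and $\lambda(F^2)\neq0$. According to Corollary \ref{denominator}, in every family $\lambda(\ind f_t)=\frac14\sum_i\sgn g_i(t)\bmod2$ for some polynomials $g_i$, and the denominator $4$ cannot be lowered.
\end{ex}

\end{document}
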